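\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{bm}
\usepackage[colorlinks, citecolor=blue, urlcolor=blue]{hyperref}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathtools}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
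\newcommand{\cX}{\mathcal{X}}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Markovian projections of It\^o semimartingales\\ can be chosen Markov}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Markovian projection of an It\^o semimartingale reproduces its one-dimensional marginal laws with differential characteristics that depend only on time and the current state. Such a process need not be Markov. We prove that it can always be chosen Markov, under exactly the hypotheses of the existence theorem of Larsson and Long, which allows jumps and path functionals. Under Gy\"ongy's original hypotheses the process is strong Markov, whereas in general no strong Markov choice exists. The proof rests on a Markov selection theorem with prescribed marginals, which also yields a Markov superposition principle and Kellerer's theorem in every dimension.
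\end{abstract}

\section{Introduction}\label{sec:1}

Consider an It\^o process $dX_t=b_t\,dt+\sigma_t\,dW_t$ in $\R^d$, whose coefficients may depend on the whole past. A \emph{Markovian projection} of $X$, or \emph{mimicking process}, is a weak solution of
\begin{equation}\label{eq:sde}
d\wh X_t=\wh b(t,\wh X_t)\,dt+\wh\sigma(t,\wh X_t)\,d\wh W_t
\end{equation}
that has the same law as $X$ at each fixed time, where
\[
\wh b(t,X_t)=\E[b_t\mid X_t],\qquad (\wh\sigma\wh\sigma^\top)(t,X_t)=\E[\sigma_t\sigma_t^\top\mid X_t].
\]
These coefficients are merely measurable. Equation~\eqref{eq:sde} may therefore have many solutions, and a solution may use its past to decide how to continue. So, despite its name, a Markovian projection need not be a Markov process. The purpose of this paper is to show that some Markovian projection always is.

The existence theory goes back to Krylov~\cite{Kr85} and Gy\"ongy~\cite{Gy}, who worked with bounded, uniformly elliptic coefficients. Brunick and Shreve~\cite{BS} replaced these conditions by integrability, and also mimicked functionals of the path such as the running maximum. Processes with jumps were treated by Bentata and Cont~\cite{BC} under continuity and non-degeneracy assumptions, and by Larsson and Long~\cite{LL1} under a growth condition. In~\cite{LL2}, Larsson and Long extended the theorem of Brunick and Shreve to It\^o semimartingales with jumps, assuming integrability alone. Neither \cite{BS} nor \cite{LL2} gives the Markov property.

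The usual route to the Markov property is uniqueness. It is taken in~\cite{BC}, and Beznea, C\^impean and R\"ockner~\cite{BCR} construct strong Markov processes with given marginals under hypotheses that include a restricted form of uniqueness. However, for $d\ge3$ uniqueness can fail even with bounded, uniformly elliptic coefficients~\cite{Nad}. Krylov's Markov selection~\cite{Kr73} dispenses with uniqueness, but does not respect prescribed marginals. Minimization of relative entropy~\cite{ABG,BL} does respect them, but needs a suitable reference measure. Recently, Pitcho~\cite{Pi1} showed that repeatedly making past and future conditionally independent leads to Markov limits, under a regularity hypothesis on the initial path measure. In~\cite{Pi2} he obtained a unique incompressible Markov measure on the integral curves of a divergence-free field that is $BV$ away from a closed countable set of times.

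The obstacle is that a weak limit of Markov laws need not be Markov. On the real line this can be overcome by finding a closed class of transition kernels. Kellerer~\cite{Ke} did so to construct a Markov martingale with given marginals, and Boubel and Juillet~\cite{BJ1,BJ2} did so to represent curves in Wasserstein space by Markov processes. The latter authors left the case $d\ge2$ open. For Kellerer's problem in $\R^d$, Pammer, Robinson and Schachermayer~\cite{PRS} obtained a positive answer after Gaussian regularization of the marginals.

In this paper we prove that, under the hypotheses of~\cite{LL2}, the mimicking process can be chosen Markov at every time (Theorem~\ref{thm:main}). To our knowledge this is new even for continuous processes, and even when $\sigma=0$. Under Gy\"ongy's hypotheses we obtain a strong Markov process. We also settle the two higher-dimensional existence problems just described, with the Markov property referring to the natural filtration. All of this follows from one selection theorem (Theorem~\ref{thm:sel}): a compact, uniformly stochastically continuous set of laws with common marginals contains a Markov law as soon as it is stable under concatenation. Instead of looking for a closed class of Markov laws, we pass to a \emph{minimal} compact stable set, prove that nearly Markov laws are dense in it, and apply Baire's theorem. Concatenation at finitely many times is a familiar tool~\cite{BJ1,BS,Ke,Pi1}, and the use of minimal sets and Baire category for separately continuous operations is borrowed from topological dynamics (see e.g.~\cite{Nam}).

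Section~\ref{sec:2} contains the main results, together with examples showing their limits. Section~\ref{sec:3} develops the selection theorem, and Section~\ref{sec:4} proves Theorem~\ref{thm:main}. Our conventions are as follows:
\begin{itemize}[topsep=0.3em, noitemsep]
\item $\R_+=[0,\infty)$, and $\mathbb S^d_+$ denotes the positive semi-definite symmetric $d\times d$ matrices.
\item $\mu(f)$ stands for $\int f\,d\mu$, and $\E_P$ for expectation under $P$.
\item A process $X$ is \emph{Markov} if, for every $t$, the families $(X_s)_{s\le t}$ and $(X_u)_{u\ge t}$ are conditionally independent given $X_t$.
\end{itemize}

\section{Main Results}\label{sec:2}

\subsection{Updating function}

For a Polish space $\cE$, let $D^\cE$ be the space of c\`adl\`ag paths $\R_+\to\cE$ with the $J_1$ topology, and let $D^d_0$ consist of the $\R^d$-valued ones that start at $0$. We write $y^t=y(t\wedge\cdot)$ and $\Delta(y,t)=y(t+\cdot)-y(t)$.

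\begin{definition}[\cite{BS,LL2}]
A map $\Phi:\cE\times D^d_0\to D^\cE$ is an \emph{updating function} if, for all $e$, $y$ and $t$, we have $\Phi(e,y)(0)=e$, $\Phi(e,y)^t=\Phi(e,y^t)^t$, and
\begin{equation}\label{eq:flow}
\Phi(e,y)(t+\cdot)=\Phi\bigl(\Phi(e,y)(t),\Delta(y,t)\bigr).
\end{equation}
\end{definition}

The basic example is $\Phi(e,y)=e+y$ on $\cE=\R^d$. Other continuous examples record, in addition, the running integral, the running supremum or the largest jump; see~\cite[Section~2.1]{LL2}.

\subsection{Semimartingale characteristics}

Fix a truncation function $h$. An $\R^d$-valued It\^o semimartingale $Y$ has \emph{differential characteristics} $(b,c,\kappa)$ if its characteristics relative to $h$ are $\int_0^\cdot b_s\,ds$, $\int_0^\cdot c_s\,ds$ and $\kappa_s(d\xi)\,ds$. Here $c$ takes values in $\mathbb S^d_+$ and each $\kappa_s$ is a L\'evy measure. For $\theta\in\R^d$ put
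\begin{equation}\label{eq:symbol}
\Psi_s(\theta)=i\theta\cdot b_s-\tfrac12\theta\cdot c_s\theta+\int_{\R^d}\bigl(e^{i\theta\cdot\xi}-1-i\theta\cdot h(\xi)\bigr)\kappa_s(d\xi).
\end{equation}
By~\cite[Theorem~II.2.42]{JS}, an adapted c\`adl\`ag process $Y$ is a semimartingale with these characteristics if and only if $e^{i\theta\cdot Y}-\int_0^\cdot e^{i\theta\cdot Y_s}\Psi_s(\theta)\,ds$ is a local martingale for every $\theta$.

\subsection{Statement of the main results}

We start from the following existence theorem.

\begin{theorem}[Larsson and Long {\cite[Theorem~2.12]{LL2}}]\label{thm:LL}
On a probability space with a right-continuous filtration $(\cF_t)$, let $Z_0$ be an $\cF_0$-measurable random variable in a Polish space $\cE$. Let $Y$ be an $\R^d$-valued It\^o semimartingale with $Y_0=0$, whose differential characteristics satisfy
\begin{equation}\label{eq:int}
\E\int_0^T\Bigl(|b_t|+|c_t|+\int_{\R^d}1\wedge|\xi|^2\,\kappa_t(d\xi)\Bigr)dt<\infty,\qquad T>0.
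\end{equation}
Let $\Phi$ be a continuous updating function and $Z=\Phi(Z_0,Y)$. Then there are Borel functions $\wh b,\wh c$ and a L\'evy kernel $\wh\kappa$ on $\R_+\times\cE$ such that, for a.e.\ $t$ and all Borel $A\subseteq\R^d$,
\begin{gather*}
\wh b(t,Z_t)=\E[b_t\mid Z_t],\qquad \wh c(t,Z_t)=\E[c_t\mid Z_t],\\
\int_A1\wedge|\xi|^2\,\wh\kappa(t,Z_t,d\xi)=\E\Bigl[\int_A1\wedge|\xi|^2\,\kappa_t(d\xi)\Bigm|Z_t\Bigr].
\end{gather*}
Moreover, some space $(\wh\Omega,\wh\cF,(\wh\cF_t),\wh\PP)$ with a right-continuous filtration carries an $\wh\cF_0$-measurable $\wh Z_0$ and a process $\wh Y$ with $\wh Y_0=0$ such that, with $\wh Z=\Phi(\wh Z_0,\wh Y)$:
\begin{enumerate}[label=(\roman*), topsep=0.3em, noitemsep]
\item $\wh Y$ is an It\^o semimartingale with differential characteristics $(\wh b,\wh c,\wh\kappa)(t,\wh Z_{t-})$;
\item $\wh Z_t$ and $Z_t$ have the same law for every $t\ge0$.
\end{enumerate}
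\end{theorem}

Our main result adds the Markov property at no cost in hypotheses.

\begin{theorem}\label{thm:main}
Under the hypotheses of Theorem~\ref{thm:LL}, let $(\wh Z_0,\wh Y)$ be the coordinates on $\wh\Omega=\cE\times D^d_0$, and let $\cF^0_t=\sigma(\wh Z_0,\wh Y^t)$. There is a probability measure $\wh\PP$ on $\wh\Omega$ such that (i) and (ii) hold, with $(\wh\cF_t)$ the usual augmentation of $(\cF^0_t)$, and in addition:
\begin{enumerate}[label=(\roman*), start=3, topsep=0.3em, noitemsep]
\item for every $t\ge0$ and every bounded Borel function $H$ on $D^d_0$,
\[
\wh\E\bigl[H(\Delta(\wh Y,t))\bigm|\cF^0_t\bigr]=\wh\E\bigl[H(\Delta(\wh Y,t))\bigm|\wh Z_t\bigr].
\]
\end{enumerate}
In particular, by~\eqref{eq:flow}, $\wh Z$ is a Markov process.
\end{theorem}

\begin{remark}\label{rem:rc}
Property (iii) also holds with $\wh\cF_t$ in place of $\cF^0_t$, for all but countably many $t$. Indeed, the spaces $L^2(\wh\cF_t)\ominus L^2(\cF^0_t)$, $t\ge0$, are mutually orthogonal subspaces of a separable Hilbert space. Example~\ref{eg:strong} shows that exceptional times can be unavoidable.
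\end{remark}

Under Gy\"ongy's hypotheses there are no exceptional times, and more is true.

\begin{corollary}\label{cor:strong}
Suppose in addition that $\cE=\R^d$, $\Phi(e,y)=e+y$, $\kappa=0$, and that for some constant $K$,
\begin{equation}\label{eq:ell}
|b_t|\le K,\qquad K^{-1}I\le c_t\le KI.
\end{equation}
Then the process $\wh Z$ of Theorem~\ref{thm:main} is strong Markov with respect to $(\wh\cF_t)$. More precisely, for each $T>0$ and bounded Borel $g$, there is a continuous function $v$ on $[0,T)\times\R^d$ such that, for every $(\wh\cF_t)$-stopping time $\tau$,
\[
\wh\E[g(\wh Z_T)\mid\wh\cF_\tau]=v(\tau,\wh Z_\tau)\quad\text{on }\{\tau<T\}.
\]
\end{corollary}

\begin{proof}
We follow the oscillation argument of Krylov and Safonov, and use their estimate in its occupation-time form (see~\cite{KS} and~\cite[Section~3]{Kr21}). Write $B_r$ for the open ball of radius $r$. The estimate provides $p,r_0\in(0,1)$, depending only on $d$ and $K$, with the following property. Let $r\le r_0$, let $X$ be a continuous It\^o process satisfying~\eqref{eq:ell} with $X_0\in B_{r/2}$, and let $\Gamma\subseteq[r^2,2r^2)\times B_r$ be a Borel set of Lebesgue measure at least $r^2|B_r|/4$. Then
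\begin{equation}\label{eq:KS}
\E\int_0^\sigma\bm1_\Gamma(u,X_u)\,du\ge pr^2,
\end{equation}
where $\sigma$ is the exit time of $(u,X_u)$ from $[0,2r^2)\times B_r$. This applies to $\wh Z$, because conditional expectation preserves~\eqref{eq:ell} and the condition $\kappa=0$.

Let $M_t=\wh\E[g(\wh Z_T)\mid\wh\cF_t]$, taken c\`adl\`ag, and let $m(dt,dz)=dt\,\wh\PP(\wh Z_t\in dz)$. By Remark~\ref{rem:rc}, there is a bounded Borel function $w$ with $M_t=w(t,\wh Z_t)$ a.s.\ for a.e.\ $t<T$. Fix $(t,z)$ and put $Q_r=[t,t+r^2)\times(z+B_r)$. Let $o(r)$ be the $m$-essential oscillation of $w$ on $Q_r$, with $o(r)=0$ if $m(Q_r)=0$. We claim that
\begin{equation}\label{eq:osc}
o(r/2)\le(1-p/4)\,o(2r)\qquad\text{if } r\le r_0 \text{ and } t+4r^2\le T.
\end{equation}

We may assume that $m(Q_{r/2})>0$. Let $w_-$ and $w_+$ be the $m$-essential infimum and supremum of $w$ on $Q_{2r}$. By right-continuity, a.s.\ $M_u\in[w_-,w_+]$ for all $u$ with $(u,\wh Z_u)\in Q_{2r}$. After changing the sign of $g$ if necessary, the set $\Gamma$ of points of $[t+\frac54r^2,t+2r^2)\times(z+B_r)$ at which $w\ge(w_-+w_+)/2$ has at least half the Lebesgue measure of that cylinder. Take $s\in[t,t+r^2/4)$, and let $\sigma$ be the first time after $s$ at which $(u,\wh Z_u)$ leaves $[s,s+2r^2)\times(z+B_r)$. On the event $\{\wh Z_s\in z+B_{r/2}\}$, for a.e.\ $u\in[s,s+2r^2]$,
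\[
M_s-w_-=\wh\E[M_{u\wedge\sigma}-w_-\mid\wh\cF_s]\ge\frac{w_+-w_-}{2}\,\wh\PP\bigl(u<\sigma,\ (u,\wh Z_u)\in\Gamma\bigm|\wh\cF_s\bigr).
\]
Average over $u$ and apply~\eqref{eq:KS} conditionally on $\wh\cF_s$. This gives $M_s-w_-\ge\frac p4(w_+-w_-)$ on that event, which proves~\eqref{eq:osc}.

By iteration, $o(r)\to0$ as $r\to0$, uniformly over $z$ and $t\le T-\eta$, for each $\eta>0$. Discard an $m$-null set for each cylinder with rational parameters. On the remaining set, $w$ is uniformly continuous in each region $\{t\le T-\eta\}$. It extends by continuity to the closure of that set in $[0,T)\times\R^d$, and then by Tietze's theorem to a continuous function $v$ on $[0,T)\times\R^d$. By right-continuity, a.s.\ $M_t=v(t,\wh Z_t)$ for all $t<T$. Optional sampling completes the proof.
\end{proof}

The next corollary strengthens the Ambrosio--Figalli--Trevisan superposition principle.

\begin{corollary}\label{cor:sup}
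Let $b$ and $c$ be Borel functions on $[0,T]\times\R^d$ with values in $\R^d$ and $\mathbb S^d_+$. Let $(\mu_t)_{t\le T}$ be a weakly continuous curve of probability measures such that $\int_0^T\mu_t(|b(t,\cdot)|+|c(t,\cdot)|)\,dt<\infty$ and, in the sense of distributions,
\[
\partial_t\mu_t=-\sum_i\partial_i(b^i\mu_t)+\frac12\sum_{i,j}\partial_i\partial_j(c^{ij}\mu_t).
\]
Then there is a continuous Markov It\^o process $X$ with marginals $\mu_t$ and differential characteristics $(b(t,X_t),c(t,X_t),0)$.
\end{corollary}

\begin{proof}
Without the word ``Markov'', this is~\cite[Theorem~2.5]{Tr}. Stop the resulting process at $T$ and apply Theorem~\ref{thm:main} with $\Phi(e,y)=e+y$. The characteristics are already functions of the state, so the projection leaves them unchanged.
\end{proof}

For instance, a curve $(\mu_t)$ of finite energy in the quadratic Wasserstein space over $\R^d$ solves the continuity equation for a field $b$ such that $\|b(t,\cdot)\|_{L^2(\mu_t)}$ is the metric speed~\cite[Theorem~8.3.1]{AGS}. It is therefore the curve of marginals of a Markov process with absolutely continuous paths whose expected action $\E\int|\dot X_t|^2dt$ equals the energy of the curve. This extends to all dimensions the existence result proved for $d=1$ in~\cite{BJ1,BJ2}.

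The selection theorem behind Theorem~\ref{thm:main} also applies outside the It\^o setting. The following consequence is proved in Section~\ref{sec:sel}.

\begin{theorem}\label{thm:kel}
Let $(\mu_t)_{t\ge0}$ be probability measures on $\R^d$ with finite first moments that increase in convex order. Then there is a Markov martingale $X$ such that $X_t$ has law $\mu_t$ for every $t\ge0$.
\end{theorem}

There is no conflict with the counterexamples in~\cite{PRS}, where the natural filtration is enlarged so as to satisfy the usual conditions. Our first example shows the same phenomenon in its simplest form.

\begin{example}[No strong Markov projection]\label{eg:strong}
Let $\zeta$ be a fair random sign, $\Phi(e,y)=e+y$ and $Z_t=\zeta(t-1)$. Then $\wh b(t,z)=z/(t-1)$ for $t\ne1$. The process $Z$ is a Markovian projection of itself, but it is not Markov at time $1$. Every mimicking process is continuous with $|\wh Z_t|=|t-1|$, so $\wh Z_t=\zeta'(t-1)$ on $[1,\infty)$ for a fair sign $\zeta'$. The Markov choice takes $\zeta'$ independent of $\wh Z_0$. For every choice, $\zeta'$ is $\bigcap_{t>1}\cF^0_t$-measurable while $\wh Z_1=0$. Hence no mimicking process is Markov, let alone strong Markov, with respect to a right-continuous filtration.
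\end{example}

The two hypotheses inherited from Theorem~\ref{thm:LL} cannot be weakened in the obvious ways, even if one asks only for (i) and (ii).

\begin{example}[Measurability of $\Phi$ is not enough]
For $\cE=\R^2$ and $d=1$, consider the Borel updating function
\[
\Phi(e,y)=\Bigl(e_1+y,\ e_2+\int_0^\cdot\bm1_{\{\limsup_n n|y(s+1/n)-y(s)|>0\}}\,ds\Bigr).
\]
Take independent standard normal variables $\zeta_1,\zeta_2$, and put $Z_0=(\zeta_1,0)$ and $Y_t=\zeta_1(\cos t-1)+\zeta_2\sin t$. Then $Z_t=(\zeta_1\cos t+\zeta_2\sin t,\,t)$, and $b_t$ is centered and independent of $Z_t$. All projected characteristics vanish, so a mimicking process would have $\wh Y=0$. Then $\wh Z$ would be constant, contradicting (ii).
\end{example}

\begin{example}[Local integrability is not enough]
Let $p$ be the standard Gaussian density on $\R^2$, and let $(\chi_n)_{n\ge1}$ be a locally finite smooth partition of unity with compact supports. The fields $v_n=2^np^{-1}(\partial_2,-\partial_1)(x_2\chi_n)$ are smooth and compactly supported, and their flows preserve $p$. Let $Z_0$ have density $p$, let $N$ be independent of $Z_0$ with $\PP(N=n)=2^{-n}$, and solve $\dot Z=v_N(Z)$. Then $Z_t$ is independent of $N$, so $\E[\,|b_t|\mid Z_t=x]=\sum_n2^{-n}|v_n(x)|$ is locally bounded. However, $\wh b=(1/p,0)$, and every solution of $\dot x=\wh b(x)$ explodes in finite time.
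\end{example}

\section{Preliminary Results}\label{sec:3}

\subsection{Canonical space}

Let $\cX$ be a Polish space with a compatible metric $\rho\le1$, and let $\mu=(\mu_t)_{t\ge0}$ be a family of probability measures on $\cX$. Equip $\cX^{\R_+}$ with the product $\sigma$-algebra, let $X$ be the coordinate process, and put
\[
\cF^X_t=\sigma(X_s:s\le t),\qquad \cG_t=\sigma(X_u:u\ge t).
\]
Let $\cM(\mu)$ be the set of laws on $\cX^{\R_+}$ with marginals $\mu$, with the topology of weak convergence of finite-dimensional distributions. By the theorems of Prokhorov, Tychonoff and Kolmogorov, it is a compact Hausdorff space. A \emph{product function} is a finite product $\prod_jg_j(X_{t_j})$ in which the $g_j$ are bounded and Borel.

\begin{lemma}\label{lem:prod}
The maps $P\mapsto\E_P[G]$, with $G$ a product function, are continuous on $\cM(\mu)$ and generate its topology.
\end{lemma}

\begin{proof}
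Approximate each $g_j$ in $L^1(\mu_{t_j})$ by continuous functions with the same bound. The resulting approximation of $\E_P[G]$ is uniform in $P$, which proves continuity. These maps separate points of a compact space, so they generate its topology.
\end{proof}

\subsection{Concatenated probability measure}

For $P,Q\in\cM(\mu)$ and $r\ge0$, let $P\otimes_rQ\in\cM(\mu)$ be the law that agrees with $P$ on $\cF^X_r$, agrees with $Q$ on $\cG_r$, and makes these two $\sigma$-algebras conditionally independent given $X_r$. It exists by gluing finite-dimensional distributions. For bounded $G$ and $H$, measurable for $\cF^X_r$ and $\cG_r$ respectively,
\begin{equation}\label{eq:concat}
\E_{P\otimes_rQ}[GH]=\int\E_P[G\mid X_r=x]\;\E_Q[H\mid X_r=x]\,\mu_r(dx).
\end{equation}
A law $P$ is Markov exactly when $P\otimes_rP=P$ for all $r$.

\begin{lemma}\label{lem:sep}
The map $(P,Q)\mapsto P\otimes_rQ$ is continuous in each variable separately.
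\end{lemma}

\begin{proof}
Fix $Q$, and take product functions $G,H$ in~\eqref{eq:concat}. The right-hand side equals $\E_P[G\,g(X_r)]$ for a bounded Borel function $g$ that does not depend on $P$. Now apply Lemma~\ref{lem:prod}. The other variable is treated symmetrically.
\end{proof}

\begin{definition}
A nonempty closed set $\cS\subseteq\cM(\mu)$ is \emph{admissible} if
\begin{enumerate}[label=(\alph*), topsep=0.3em, noitemsep]
\item $P\otimes_rQ\in\cS$ for all $P,Q\in\cS$ and $r\ge0$;
\item $\lim_{u\to t}\sup_{P\in\cS}\E_P[\rho(X_t,X_u)]=0$ for every $t\ge0$.
\end{enumerate}
It is \emph{minimal} if it has no admissible proper subset.
\end{definition}

By compactness, the intersection of a chain of admissible sets is admissible. Hence, by Zorn's lemma, every admissible set contains a minimal one.

\subsection{Approximation results}

Fix an admissible set $\cS$. A \emph{test pair} is a pair $\alpha=(s,f)$, where $s\ge0$ is called its starting time and $f:\cX\to\R^k$ is bounded and Borel, for some $k\ge1$. Put $\|\alpha\|^2=\mu_s(|f|^2)$. For $t\ge s$ and $P\in\cS$, define
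\[
\phi_\alpha(t,P)=\E_P\bigl|\E_P[f(X_s)\mid X_t]\bigr|^2,\qquad
\psi_\alpha(t,P)=\E_P\bigl|\E_P[f(X_s)\mid\cG_t]\bigr|^2.
\]
Then $0\le\phi_\alpha\le\psi_\alpha\le\|\alpha\|^2$, and $\psi_\alpha-\phi_\alpha$ is the squared $L^2$ distance between the two conditional expectations. We measure the failure of the Markov property by the \emph{defect}
\[
\delta_\alpha(P)=\sup_{t\ge s}\bigl(\psi_\alpha(t,P)-\phi_\alpha(t,P)\bigr).
\]
For a finite set $F$ of test pairs and $\eps>0$, let
\[
\cA(F,\eps)=\{P\in\cS:\delta_\alpha(P)\le\eps\text{ for all }\alpha\in F\}.
\]

\begin{lemma}\label{lem:lsc}
Let $\alpha=(s,f)$ be a test pair.
\begin{enumerate}[label=(\roman*), topsep=0.3em, noitemsep]
\item $\phi_\alpha$ is jointly lower semicontinuous on $[s,\infty)\times\cS$.
\item $\psi_\alpha(t,\cdot)$ is lower semicontinuous for each $t\ge s$.
\item $\psi_\alpha(\cdot,P)$ is nonincreasing and right-continuous for each $P\in\cS$.
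\end{enumerate}
\end{lemma}

\begin{proof}
Bounded Lipschitz functions are dense in every $L^2(\mu_t)$, so
\[
\phi_\alpha(t,P)=\sup_g\E_P\bigl[2f(X_s)\cdot g(X_t)-|g(X_t)|^2\bigr],
\]
where $g$ ranges over the bounded Lipschitz maps $\cX\to\R^k$. Each expectation is continuous in $P$ by Lemma~\ref{lem:prod}. By (b), it is also continuous in $t$, uniformly in $P$. This proves (i).

Likewise, $\psi_\alpha(t,P)=\sup_H\E_P[2f(X_s)\cdot H-|H|^2]$, where the components of $H$ range over linear combinations of product functions involving only times $\ge t$. This proves (ii).

Finally, $\cG_t$ decreases in $t$, and (b) shows that $\cG_t=\bigvee_{q>t}\cG_q$ up to $P$-null sets. So (iii) follows from $L^2$ martingale convergence.
\end{proof}

For $\alpha=(s,f)$ and $r\ge s$, define the test pair $\alpha^{P,r}=(r,f')$, where $f'$ is a bounded Borel function with $f'(X_r)=\E_P[f(X_s)\mid X_r]$. Note that $\|\alpha^{P,r}\|^2=\phi_\alpha(r,P)$. The next lemma says that defects do not accumulate under concatenation.

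\begin{lemma}\label{lem:defect}
Let $P,Q\in\cS$, $R=P\otimes_rQ$ and $\alpha=(s,f)$. If $s\ge r$, then $\delta_\alpha(R)=\delta_\alpha(Q)$. If $s<r$, then
\begin{equation}\label{eq:defect}
\delta_\alpha(R)\le\max\Bigl\{\sup_{s\le t<r}\bigl(\psi_\alpha(t,P)-\phi_\alpha(t,P)\bigr),\ \delta_{\alpha^{P,r}}(Q)\Bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
The first claim holds because $R=Q$ on $\cG_r$. Suppose that $s<r$. For $s\le t<r$ we have $\phi_\alpha(t,R)=\phi_\alpha(t,P)$, and conditional independence gives
\[
\E_R[f(X_s)\mid\cG_t]=\E_P[f(X_s)\mid X_u,\ t\le u\le r].
\]
Hence $\psi_\alpha(t,R)\le\psi_\alpha(t,P)$. For $t\ge r$, we use $\E_R[f(X_s)\mid\cG_r]=f'(X_r)$ and the tower property. They give $\phi_\alpha(t,R)=\phi_{\alpha^{P,r}}(t,Q)$ and $\psi_\alpha(t,R)=\psi_{\alpha^{P,r}}(t,Q)$.
\end{proof}

\begin{lemma}\label{lem:greedy}
Every set $\cA(F,\eps)$ is nonempty.
\end{lemma}

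\begin{proof}
First let $F=\{\alpha\}$ with $\alpha=(s,f)$. We use induction on $n\ge1$ to prove the claim for all test pairs with $\|\alpha\|^2\le n\eps$. For $n=1$, every $P\in\cS$ works. For $n>1$, take any $P\in\cS$. If $\phi_\alpha(t,P)>\|\alpha\|^2-\eps$ for all $t\ge s$, then $\delta_\alpha(P)\le\eps$. Otherwise, by Lemma~\ref{lem:lsc}(i), there is a smallest $r$ with $\phi_\alpha(r,P)\le\|\alpha\|^2-\eps$, and $r>s$ because $\phi_\alpha(s,P)=\|\alpha\|^2$. Since $\|\alpha^{P,r}\|^2\le(n-1)\eps$, the induction hypothesis gives $Q\in\cS$ with $\delta_{\alpha^{P,r}}(Q)\le\eps$. On $[s,r)$ we have $\psi_\alpha(\cdot,P)-\phi_\alpha(\cdot,P)<\eps$. Thus~\eqref{eq:defect} gives $\delta_\alpha(P\otimes_rQ)\le\eps$.

For general $F$, we use induction on the number of distinct starting times. Pairs with the same starting time can be stacked into one vector-valued pair, whose defect dominates each of theirs. This settles the case of one starting time. In general, it lets us assume that a single pair $\alpha\in F$ has the earliest starting time. Let $r$ be the next starting time, and choose $P\in\cA(\{\alpha\},\eps)$. The set $F'=(F\setminus\{\alpha\})\cup\{\alpha^{P,r}\}$ has one starting time fewer than $F$, so there is $Q\in\cA(F',\eps)$. By Lemma~\ref{lem:defect}, $P\otimes_rQ\in\cA(F,\eps)$.
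\end{proof}

\begin{proposition}\label{prop:dense}
If $\cS$ is minimal, then every set $\cA(F,\eps)$ is dense in $\cS$.
\end{proposition}

\begin{proof}
Let $\cS'=\bigcap_{F,\eps}\overline{\cA(F,\eps)}$. The sets $\cA(F,\eps)$ are nonempty and directed downwards, so $\cS'$ is nonempty and compact. It inherits (b) from $\cS$. By minimality, it suffices to show that $\cS'$ satisfies (a).

Let $P,Q\in\cS'$, and fix $r$, $F$ and $\eps$. Take any $P'\in\cA(F,\eps)$. Let $F'$ be obtained from $F$ by replacing each pair $\alpha$ with starting time less than $r$ by $\alpha^{P',r}$. By Lemma~\ref{lem:defect},
\[
P'\otimes_rQ'\in\cA(F,\eps)\qquad\text{for all }Q'\in\cA(F',\eps).
\]
Since $Q\in\overline{\cA(F',\eps)}$, continuity in the second variable gives $P'\otimes_rQ\in\overline{\cA(F,\eps)}$. This holds for every $P'\in\cA(F,\eps)$. Since $P\in\overline{\cA(F,\eps)}$, continuity in the first variable now gives $P\otimes_rQ\in\overline{\cA(F,\eps)}$. As $F$ and $\eps$ were arbitrary, $P\otimes_rQ\in\cS'$.
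\end{proof}

\subsection{Markov selection}\label{sec:sel}

\begin{theorem}\label{thm:sel}
Every admissible set contains a Markov law.
\end{theorem}

\begin{proof}
We may assume that $\cS$ is minimal. Interiors and boundaries are taken in $\cS$. For a test pair $\alpha=(s,f)$, a time $q>s$ and a level $\ell\in\R$, put
\[
C(\alpha,q,\ell)=\{P\in\cS:\phi_\alpha(t,P)\le\ell\text{ for some }t\in[s,q]\}.
\]
By Lemma~\ref{lem:lsc}(i), this is the projection of a compact subset of $[s,q]\times\cS$. Hence it is closed, and its boundary is nowhere dense. We claim that
\begin{equation}\label{eq:interior}
\psi_\alpha(q,P)\le\ell\qquad\text{for all $P$ in the interior of }C(\alpha,q,\ell).
\end{equation}
Indeed, if $P'\in C(\alpha,q,\ell)\cap\cA(\{\alpha\},\eps)$, then for some $t\in[s,q]$,
\[
\psi_\alpha(q,P')\le\psi_\alpha(t,P')\le\phi_\alpha(t,P')+\eps\le\ell+\eps.
\]
By Proposition~\ref{prop:dense}, every interior point $P$ lies in the closure of the set of such $P'$. Lemma~\ref{lem:lsc}(ii) gives $\psi_\alpha(q,P)\le\ell+\eps$, and~\eqref{eq:interior} follows.

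For each rational $s\ge0$, choose a countable set of bounded Borel functions $f$ that is dense in $L^2(\mu_s)$. Let $\mathcal D$ be the resulting countable set of test pairs $(s,f)$. Compact Hausdorff spaces are Baire spaces. So there is $P\in\cS$ that lies on none of the boundaries of the sets $C(\alpha,q,\ell)$ with $\alpha\in\mathcal D$ and $q,\ell$ rational.

Let $\alpha=(s,f)\in\mathcal D$, and let $t\ge s$ be any real number. For rational $q>t$ and $\ell>\phi_\alpha(t,P)$, the law $P$ belongs to $C(\alpha,q,\ell)$, hence to its interior. Therefore $\psi_\alpha(q,P)\le\ell$. Let $q\downarrow t$ and $\ell\downarrow\phi_\alpha(t,P)$. By Lemma~\ref{lem:lsc}(iii) we obtain $\psi_\alpha(t,P)=\phi_\alpha(t,P)$, that is,
\begin{equation}\label{eq:markov}
\E_P[f(X_s)\mid\cG_t]=\E_P[f(X_s)\mid X_t].
\end{equation}

By density, \eqref{eq:markov} holds for all bounded Borel $f$ when $s$ is rational. For real $s<t$ and bounded continuous $f$, it follows from (b) by approximating $s$ with rationals. It then extends to all bounded Borel $f$, and it is trivial for $s=t$. Finally, let $s_1<\dots<s_n\le t$. Conditioning successively on $\cG_{s_2},\dots,\cG_{s_n},\cG_t$ shows that $\E_P[\prod_jf_j(X_{s_j})\mid\cG_t]$ is a function of $X_t$. Thus $\cF^X_t$ and $\cG_t$ are conditionally independent given $X_t$, for every $t$.
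\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kel}]
Let $\cS$ be the set of martingale laws in $\cM(\mu)$. For finite $I\subset\R_+$, consider the laws in $\cM(\mu)$ under which $(X_t)_{t\in I}$ is a martingale. They form a nonempty set by Strassen's theorem~\cite{St}, and a closed set because the marginals are fixed and integrable. By compactness, $\cS$ is nonempty and closed. It satisfies (a) by~\eqref{eq:concat}.

Put $V(x)=\sqrt{1+|x|^2}$, and suppose first that $t\mapsto\mu_t(V)$ is continuous. By strict convexity, $D(x,y)=V(y)-V(x)-\nabla V(x)\cdot(y-x)$ is nonnegative, and is at least some $k_{R,\eta}>0$ when $|x|\le R$ and $|y-x|\ge\eta$. For $P\in\cS$ and $s\le u$ we have $\E_P[D(X_s,X_u)]=\mu_u(V)-\mu_s(V)$, and so
\[
P(|X_u-X_s|\ge\eta)\le\frac{\mu_s(V)}{R}+\frac{\mu_u(V)-\mu_s(V)}{k_{R,\eta}}.
\]
This gives (b), and Theorem~\ref{thm:sel} applies.

The general case follows by a time change, as in~\cite{BHS}. A martingale with marginals $\mu$ has one-sided limits in $L^1$. Let $\mu_{t\pm}$ be their laws, with $\mu_{0-}=\mu_0$. Put $A(t)=t+\mu_t(V)-\mu_0(V)$ and $A(0-)=0$. Define $\nu_{A(t)}=\mu_t$ and $\nu_{A(t\pm)}=\mu_{t\pm}$, and interpolate affinely on $[A(t-),A(t)]$ and $[A(t),A(t+)]$. This is consistent, because two laws in convex order that give $V$ the same integral are equal. The family $(\nu_a)_{a\ge0}$ increases in convex order, and $a\mapsto\nu_a(V)$ is $1$-Lipschitz. If $X$ is a Markov martingale with marginals $\nu$, then $(X_{A(t)})_{t\ge0}$ is one with marginals $\mu$.
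\end{proof}

\subsection{A lemma on updating functions}

We will use the following standard property of the $J_1$ topology:
\begin{equation}\label{eq:J1}
x_n\to x,\quad u_n\to u,\quad x\text{ continuous at }u\quad\Longrightarrow\quad x_n(u_n)\to x(u).
\end{equation}
Every c\`adl\`ag path is continuous at $0$.

\begin{lemma}\label{lem:phi}
Let $\Phi$ be a continuous updating function. If $y$ is continuous at $t$, then so is $z=\Phi(e,y)$.
\end{lemma}

\begin{proof}
Let $t>0$ and $\eta_n\downarrow0$ with $\eta_n<t$. Compose $\Delta(y,t-\eta_n)$ with the time change $u\mapsto u+(u\wedge\eta_n)$. The result differs from $\Delta(y,t)$, uniformly, by at most twice the oscillation of $y$ on $[t-\eta_n,t+\eta_n]$. Hence $\Delta(y,t-\eta_n)\to\Delta(y,t)$ in $D^d_0$. By~\eqref{eq:flow} and the continuity of $\Phi$,
\[
z(t-\eta_n+\cdot)=\Phi\bigl(z(t-\eta_n),\Delta(y,t-\eta_n)\bigr)\longrightarrow\Phi\bigl(z(t-),\Delta(y,t)\bigr)\quad\text{in }D^\cE.
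\]
Evaluating at $\eta_n\to0$ and using~\eqref{eq:J1}, we get $z(t)=z(t-)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:4}

We show that the set of all mimicking laws is compact and stable under concatenation, and then apply Theorem~\ref{thm:sel}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mu_t$ be the law of the original variable $Z_t$. From now on we work on $\wh\Omega=\cE\times D^d_0$ and omit the hats on $Y$ and $Z=\Phi(Z_0,Y)$.

\medskip
\emph{Step 1: The set of mimicking laws.}\quad Put
\[
\lambda_t(z)=|\wh b(t,z)|+|\wh c(t,z)|+\int1\wedge|\xi|^2\,\wh\kappa(t,z,d\xi).
\]
By~\eqref{eq:int} and Jensen's inequality, $\int_0^T\mu_t(\lambda_t)\,dt<\infty$ for all $T$. Let $\Psi(t,z,\theta)$ be given by~\eqref{eq:symbol} with $(\wh b,\wh c,\wh\kappa)(t,z)$ in place of $(b_s,c_s,\kappa_s)$. For a constant $C$ depending only on $h$ and $d$,
\begin{equation}\label{eq:Psi}
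|\Psi(t,z,\theta)|\le C(1+|\theta|^2)\lambda_t(z),\qquad\lim_{\theta\to0}\Psi(t,z,\theta)=0.
\end{equation}
For $s\le t$, define
\[
N^\theta_{s,t}=e^{i\theta\cdot(Y_t-Y_s)}-1-\int_s^te^{i\theta\cdot(Y_u-Y_s)}\Psi(u,Z_u,\theta)\,du.
\]
Let $\cP$ be the set of laws $P$ on $\wh\Omega$ under which $Z_t$ has law $\mu_t$ for all $t$, and
\begin{equation}\label{eq:mp}
\E_P[N^\theta_{s,t}\mid\cF^0_s]=0\qquad\text{for all $s\le t$ and $\theta\in\R^d$}.
\end{equation}

The marginal constraint and~\eqref{eq:Psi} make $\sup_{t\le T}|N^\theta_{0,t}|$ integrable. Since $N^\theta_{0,t}-N^\theta_{0,s}=e^{i\theta\cdot Y_s}N^\theta_{s,t}$, condition~\eqref{eq:mp} says that $N^\theta_{0,\cdot}$ is an $(\cF^0_t)$-martingale. By right-continuity, it is then a martingale for the usual augmentation as well. By the criterion following~\eqref{eq:symbol}, every $P\in\cP$ satisfies (i) and (ii). Conversely, by the same criterion and the tower property, the law of the pair provided by Theorem~\ref{thm:LL} lies in $\cP$. In particular, $\cP$ is nonempty.

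\medskip
\emph{Step 2: Tightness.}\quad Let $P\in\cP$, and let $\sigma\le\tau\le T$ be stopping times of the augmented filtration. Optional sampling gives
\[
\bigl|1-\E_Pe^{i\theta\cdot(Y_\tau-Y_\sigma)}\bigr|\le\E_P\int_\sigma^\tau|\Psi(u,Z_u,\theta)|\,du.
\]
For $R\ge1$, replace $\theta$ by $\theta/R$ and integrate against the standard Gaussian measure $\gamma(d\theta)$. This yields
\begin{equation}\label{eq:tight}
\E_P\bigl[1-e^{-|Y_\tau-Y_\sigma|^2/(2R^2)}\bigr]\le\E_P\int_\sigma^\tau\lambda^R_u(Z_u)\,du,\qquad
\lambda^R_u(z)\coloneqq\int|\Psi(u,z,\theta/R)|\,\gamma(d\theta).
\end{equation}
By~\eqref{eq:Psi}, $\lambda^R\le C'\lambda$ with $C'=C(1+d)$, and $\lambda^R\to0$ pointwise as $R\to\infty$.

Take $\sigma=0$ and $\tau=T\wedge\inf\{t:|Y_t|>R\}$. Then
\[
(1-e^{-1/2})\sup_{P\in\cP}P\Bigl(\sup_{t\le T}|Y_t|>R\Bigr)\le\int_0^T\mu_u(\lambda^R_u)\,du\longrightarrow0\qquad(R\to\infty).
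\]
Next take $R=1$ and $\tau\le\sigma+\eta$. For every $L>0$, the right-hand side of~\eqref{eq:tight} is at most
\[
C'L\eta+C'\int_0^T\mu_u\bigl(\lambda_u\bm1_{\{\lambda_u>L\}}\bigr)\,du.
\]
Hence it tends to $0$ with $\eta$, uniformly in $P$, $\sigma$ and $\tau$. By Aldous' criterion~\cite[Theorem~VI.4.5]{JS}, the laws of $Y$ under $P\in\cP$ are tight. The law of $Z_0$ is fixed, so $\cP$ is tight.

\medskip
\emph{Step 3: Compactness.}\quad Let $P_n\in\cP$ converge weakly to a law $P$. By~\eqref{eq:tight},
\[
\E_{P_n}\bigl[1-e^{-|Y_t-Y_s|^2/2}\bigr]\le C'\int_s^t\mu_u(\lambda_u)\,du.
\]
This bound passes to $P$ for all $s\le t$ outside a countable set. It follows that $Y$ has no fixed time of discontinuity under $P$. By Lemma~\ref{lem:phi}, neither has $Z$. Skorokhod's representation theorem, the continuity of $\Phi$ and~\eqref{eq:J1} now show that, whenever $t^j_n\to t^j$ for $j=1,\dots,k$,
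\begin{equation}\label{eq:fdd}
P_n\circ\bigl((Y_{t^j_n},Z_{t^j_n})_{j\le k}\bigr)^{-1}\Rightarrow P\circ\bigl((Y_{t^j},Z_{t^j})_{j\le k}\bigr)^{-1}.
\end{equation}
In particular, $Z_t$ has law $\mu_t$ under $P$ for every $t$.

Let $G$ be a bounded continuous function of $Z_0$ and of finitely many values of $Y$ at times $\le s$. For a.e.\ $u$, the function $\Psi(u,\cdot,\theta)$ lies in $L^1(\mu_u)$, and can be approximated there by bounded continuous functions. Since $Z_u$ has law $\mu_u$ under all the measures involved, \eqref{eq:fdd} gives
\[
\E_{P_n}\bigl[Ge^{i\theta\cdot(Y_u-Y_s)}\Psi(u,Z_u,\theta)\bigr]\to\E_P\bigl[Ge^{i\theta\cdot(Y_u-Y_s)}\Psi(u,Z_u,\theta)\bigr].
\]
These terms are bounded by a constant times $\mu_u(\lambda_u)$. Dominated convergence in $u$ yields $\E_P[GN^\theta_{s,t}]=\lim_n\E_{P_n}[GN^\theta_{s,t}]=0$. Thus $P\in\cP$, and $\cP$ is compact.

\medskip
\emph{Step 4: Concatenation.}\quad For $P,Q\in\cP$ and $r\ge0$, define a law $P*_rQ$ on $\wh\Omega$ as follows. Draw $(Z_0,Y^r)$ according to $P$, which determines $Z_r$. Given this, draw $\Delta(Y,r)$ from the kernel $Q(\Delta(Y,r)\in\cdot\mid Z_r=z)$ evaluated at $z=Z_r$. Then $P*_rQ$ agrees with $P$ on $\cF^0_r$, and gives $(Z_r,\Delta(Y,r))$ the same law as $Q$ does. By~\eqref{eq:flow}, $Z_t$ has law $\mu_t$ under $P*_rQ$ for all $t$.

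It suffices to check~\eqref{eq:mp} for $t\le r$ and for $s\ge r$. In the first case it is inherited from $P$. In the second, $N^\theta_{s,t}$ is a function of $(Z_r,\Delta(Y,r))$. Let $G_1$ be bounded and $\cF^0_r$-measurable, and let $G_2$ be a bounded Borel function of $\Delta(Y^s,r)$. With $g_1(z)=\E_P[G_1\mid Z_r=z]$,
\[
\E_{P*_rQ}[G_1G_2N^\theta_{s,t}]=\E_Q[g_1(Z_r)G_2N^\theta_{s,t}]=0.
\]
Such products $G_1G_2$ generate $\cF^0_s$, so $P*_rQ\in\cP$. Note that (iii) is precisely the statement that $\wh\PP*_r\wh\PP=\wh\PP$ for all $r$.

\medskip
\emph{Step 5: Selection.}\quad The marginals of $(Z,Y)$ may vary over $\cP$, and $Z$ alone need not determine $Y$. We resolve both difficulties by recording $Y$ on a torus with a random origin. Let $\mathbb T=\R^{2d}/\mathbb Z^{2d}$, and define $\iota:\R^d\to\mathbb T$ by $\iota(y)=(y,\sqrt2\,y)\bmod\mathbb Z^{2d}$. This is a continuous injective homomorphism, with a Borel inverse on its range. For $P\in\cP$, let $U$ be uniform on $\mathbb T$ and independent of $(Z_0,Y)$, and let $J(P)$ be the law of the process
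\[
X_t=\bigl(Z_t,\,U+\iota(Y_t)\bigr)\in\cX\coloneqq\cE\times\mathbb T.
\]
Its marginal at time $t$ is the product of $\mu_t$ and the uniform law, whatever $P$ is. The map $J$ is injective, because $X$ determines $Z_0$ and each $\iota(Y_t)$. It is continuous by~\eqref{eq:fdd}, so $\cS=J(\cP)$ is compact.

The set $\cS$ satisfies (b). Otherwise, by compactness of $\cP$, there would be $P_n\to P$ in $\cP$ and $t_n\to t$ such that $\E_{J(P_n)}[\rho(X_t,X_{t_n})]$ stays away from $0$, contrary to~\eqref{eq:fdd}.

To verify (a), put $W=U+\iota(Y_r)$. This variable is uniform and independent of $(Z_0,Y)$, and $X_t=(Z_t,W+\iota(Y_t-Y_r))$ for all $t$. Thus $(X_t)_{t\le r}$ is a fixed function of $(W,Z_0,Y^r)$, while $(X_t)_{t\ge r}$ is a fixed function of $(W,Z_r,\Delta(Y,r))$. Under $P*_rQ$, the first triple has the same law as under $P$, and the second has the same law as under $Q$. They are conditionally independent given $(Z_r,W)=X_r$. Therefore
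\begin{equation}\label{eq:J}
J(P*_rQ)=J(P)\otimes_rJ(Q),
\end{equation}
and $\cS$ is admissible.

By Theorem~\ref{thm:sel}, there is $\wh\PP\in\cP$ such that $J(\wh\PP)$ is Markov. By~\eqref{eq:J} and the injectivity of $J$, we have $\wh\PP*_r\wh\PP=\wh\PP$ for every $r$. So $\wh\PP$ satisfies (i), (ii) and (iii).
\end{proof}

\begin{remark}
Concatenation is not jointly continuous in general, and the proof never needs it to be. In Proposition~\ref{prop:dense} the law used before time $r$ is chosen first. It carries finitely many test pairs to finitely many test pairs at time $r$, and only then is the law used after time $r$ chosen. The selection is not constructive, and we make no claim of uniqueness.

The argument also uses that deterministic times are totally ordered, and that any two laws in $\cS$ can be joined at each of them. Both facts fail for stopping times. Example~\ref{eg:strong} rules out the strong Markov property in its usual sense. We do not know whether it can always be achieved for stopping times of the unaugmented filtration $(\cF^0_t)$.
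\end{remark}

\end{document}
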